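\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\sD}{\mathsf{D}}
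\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\ext}{\operatorname{ext}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Restriction measures for every central charge]{The classification of
Malliavin--Kontsevich--Suhov measures for every central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all locally finite measures on Jordan curves, positive or complex,
which satisfy conformal restriction with a central charge $c\in\C$. If
$c\in(-\infty,1]$, they are the multiples of the SLE loop measure. For every
other $c$, there is only the zero measure. This confirms the prediction that no
loop measure exists for $c>1$, rules out the complex measures proposed by Baverez
and Jego, and shows that the strong local finiteness assumed by Kontsevich and
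Suhov is automatic. For positive measures, the bound $c\le1$ persists when Jordan
curves are replaced by arbitrary continua separating two points. The proofs rest
on a free field formula for the moments of the Riemann map, valid for all $c$.
For $c>1$, this formula forces a bounded domain to have infinite area.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and overview}
Conformal restriction describes how the law of a random curve responds when its
domain is made smaller. It was studied for chordal SLE by Lawler, Schramm and
Werner \cite{LSW03}. Kontsevich and Suhov \cite{KS07} formulated it for loops, and
conjectured that each central charge $c\le1$ carries exactly one locally finite
measure, up to a constant. These are now called Malliavin--Kontsevich--Suhov (MKS)
measures. They were constructed for $c=0$ in \cite{Wer08}, for $c=-2$ in
\cite{BD16}, for $c\in(0,1]$ in \cite{KW16}, and for all $c\le1$ by Zhan
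\cite{Zha21}. Uniqueness is due to Werner for $c=0$, and to Baverez and Jego
\cite{BJ24} for all $c\le1$. Cai and Gao found other proofs for $c\in(0,1]$
\cite{CG25,CG26}. The chordal and radial analogues have since been settled for
$c\le1$ \cite{CG25,Cai26,Xie26}.

All these results concern positive measures with $c\le1$. To our knowledge, the
following three questions have remained open.
\begin{enumerate}
\item \emph{Is there a positive measure with $c>1$?} The expected answer is no;
see \cite{Ben16} and the remark closing \cite[Section 6]{BJ24}.
\item \emph{Is there a complex measure for $c\notin(-\infty,1]$?} The same remark
suggests that there should be one for complex $c$.
\item \emph{Does local finiteness imply finite mass for the non-contractible loops
of every compact annulus?} Kontsevich and Suhov add this ``strong local
finiteness'' as an assumption \cite[Section 2.5]{KS07}. Conditions of this kind
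are part of the definition in \cite{GQW25,CG25,CG26}. The proof in \cite{BJ24}
also uses a global bound, when it normalises the law of the shape of the loop to
be a probability measure.
\end{enumerate}
We show that the answers are no, no and yes.

\subsection{Classification of restriction measures}\leavevmode

\textbf{Curves and continua.} Let $\cJ$ be the set of Jordan curves in $\hat\C$.
Let $\cK$ be the set of compact connected subsets of $\C\setminus\{0\}$ which
separate $0$ from $\infty$, and put $\cJ_{0,\infty}=\cJ\cap\cK$. These spaces carry
the Hausdorff topology. A \emph{complex measure} is a product $\mu=u|\mu|$ of a
positive $\sigma$-finite Borel measure $|\mu|$ and a Borel function $u$ of modulus
one. It is \emph{locally finite} if every point has a neighbourhood of finite
$|\mu|$-mass.

\textbf{Brownian loops.} For disjoint non-polar compact sets $A,B$, we write
$\Lambda^*(A,B)\in\R$ for the renormalised mass of Brownian loops hitting both
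\cite{FL13}. It is obtained by discarding the loops which meet a disc of radius
$\eps$, subtracting $\log|\log\eps|$ and letting $\eps\to0$. It is M\"obius
invariant. Given $c\in\C$ and a domain $D$ conformally equivalent to $\D$, set
\[
\dd\mu_D(\eta)=\mathbf 1_{\eta\subset D}\,e^{\frac c2\Lambda^*(\eta,\partial D)}\,
\dd\mu(\eta).
\]

\begin{definition}
A complex measure $\mu$ on $\cJ$ is a \emph{restriction measure} with central
charge $c$ if $\Phi_*\mu_{D_1}=\mu_{D_2}$ for every conformal map
$\Phi:D_1\to D_2$ between such domains. A complex measure on $\cJ_{0,\infty}$ or
$\cK$ is a \emph{weak restriction measure based at $0$} if this holds whenever
$D_1,D_2\subset\C$ contain $0$ and $\Phi(0)=0$. Exchanging $0$ and $\infty$ defines
weak restriction measures \emph{based at $\infty$}.
\end{definition}

For $c\le1$, let $\kappa\in(0,4]$ solve
$c=1-6(2/\sqrt\kappa-\sqrt\kappa/2)^2$. We denote by $\nu_c$ the SLE$_\kappa$ loop
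measure, and also its restriction to $\cJ_{0,\infty}$. It is a non-zero, positive,
locally finite restriction measure with central charge $c$, and it gives finite
mass to the curves of $\cJ_{0,\infty}$ in any compact annulus
$\{a\le|w|\le b\}$ (\cite{Zha21}; see also \cite[Section 2.2]{GQW25} and
\cite[Appendix B]{BJ24}). We use nothing else about SLE.

\begin{theorem}[Classification]\label{T:main}
Let $c\in\C$. Let $\mu$ be a locally finite complex restriction measure on $\cJ$,
or a locally finite complex weak restriction measure on $\cJ_{0,\infty}$, with
central charge $c$.
\begin{enumerate}
\item If $c\in(-\infty,1]$, then $\mu$ is a complex multiple of $\nu_c$.
\item If $c\notin(-\infty,1]$, then $\mu=0$.
\end{enumerate}
\end{theorem}

Local finiteness is only used near the unit circle. Some finiteness assumption is
necessary, see Remark \ref{R:counting}.

One might suspect that for $c>1$ the loops merely cease to be simple. The next
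result excludes this. The \emph{outer boundary} of $\eta\in\cK$ is the boundary of
the component of $\hat\C\setminus\eta$ containing $\infty$.

\begin{theorem}[Arbitrary continua]\label{T:continua}
Let $\mu$ be a non-zero, positive, locally finite weak restriction measure on
$\cK$, based at $0$, with central charge $c\in\R$. Then $c\le1$. Moreover, the
outer boundary is $\mu$-a.e.\ a Jordan curve, and its law is $C\nu_c$ for some
$C\in(0,\infty]$.
\end{theorem}

For non-simple SLE loops, the identification of the outer boundary is the duality
theorem \cite[Theorem 7.1]{BJ24}.

\textbf{Proof strategy.} As in \cite{CP14,BJ24}, we differentiate the restriction
property to obtain relations between the moments of the Taylor coefficients of the
Riemann map. The steps are as follows.
\begin{itemize}
\item We localise the relations by a cutoff in the electrical thickness, and solve
them in a Fock space. This works for all $c\in\C$.
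\item For $c\le1$, we compare $\mu$ with $\nu_c$ by a Fubini argument, modelled on
the classical proof of uniqueness of Haar measure. Testing an unknown measure
against $\nu_c$ is also proposed, in a different form, in \cite{Xie26}.
\item For $1<c<25$, we show that the Riemann map has derivative $e^{L-o(L)}$ at a
given point at distance $e^{-L}$ from the circle with probability at least
$e^{-(25-c)L/24-o(L)}$. A bounded domain has room for only $e^{o(L)}$ such points
out of $e^L$, which forces $(25-c)/24\ge1$. The case $c\ge25$ is easier.
\item For non-real $c$, we show that a real ergodic average would converge weakly
to $12/(25-c)$.
\end{itemize}
For $c\le1$, the exponent $(25-c)/24=(4+\kappa)^2/(16\kappa)$ is known from the
multifractal spectrum of SLE \cite{Dup00,BS09}. Here it has to be derived from
restriction alone.

\subsection{Setup}\label{SS:setup}
The inversion $w\mapsto1/w$ preserves $\nu_c$ and exchanges the two kinds of weak
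restriction measures. From now on they are \emph{based at $\infty$} unless stated
otherwise, and measures on $\cJ_{0,\infty}$ are viewed as measures on $\cK$.

Let $\cU$ be the compact space of univalent functions
$f(z)=z(1+\sum_{n\ge1}a_nz^n)$ on $\D$. For $\eta\in\cK$, let $\inte(\eta)$ be the
component of $\hat\C\setminus\eta$ containing $0$. Define $r\in\R$ and $f\in\cU$ by
$\inte(\eta)=e^rf(\D)$, and let $e^R$ be the logarithmic capacity of $\eta$. By
Carath\'eodory's kernel theorem, $r$, $f$ and $R$ are continuous in $\eta$. The
\emph{electrical thickness} is
\[
\theta=R-r\ge0 .
\]
Let $\mu^\#$ be the restriction of $\mu$ to $\{0\le R<1\}$. For $T>0$, we call a
weak restriction measure $\mu$ on $\cK$ \emph{$T$-admissible} if
$|\mu^\#|(\theta<T)<\infty$.

We give $a_n$ degree $n$, and define polynomials $\gamma_n,\delta_n,g_{mn}$ in
$a=(a_1,a_2,\dots)$ by
\begin{gather*}
\gamma(z)=\log\frac{f(z)}z=\sum_{n\ge1}\gamma_nz^n,\qquad
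\delta(z)=\log\frac{zf'(z)}{f(z)}=\sum_{n\ge1}\delta_nz^n,\\
g(z,w)=\log\frac{f(z)-f(w)}{z-w}-\gamma(z)-\gamma(w)=\sum_{m,n\ge1}g_{mn}z^mw^n .
\end{gather*}
They have rational coefficients and are homogeneous of degrees $n$, $n$ and $m+n$.

\subsection{The moments of the Riemann map}
Let $\cT$ be the space of smooth complex functions on $[0,\infty)$ with compact
support in $[0,T)$. For each $z\in\C$, the operator $\partial_\theta-z$ is
bijective on $\cT$, with inverse
$\chi\mapsto-\int_\theta^\infty e^{z(\theta-s)}\chi(s)\dd s$. Hence every rational
function of
\[
\sD=\frac{c-1}{24}-\frac12\partial_\theta
\]
acts on $\cT$, and commutes with the shifts $\chi\mapsto\chi(\cdot+s)$, $s\ge0$.

Let $P$ be an indeterminate, to be thought of as a square root of $\sD$, and let
$\C(P)$ be the field of rational functions. Fix $Q\in\C$ and $\Delta\in\C(P)$ with
\[
Q^2=\frac{25-c}6,\qquad \Delta=P^2+\frac{Q^2}4 .
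\]
For $T$-admissible $\mu$ and $\chi\in\cT$, define a $\C$-linear form $M_\chi$ on
$\C(P)[a,\bar a]$ by
\[
M_\chi\big(h(P^2)G\big)=\int(h(\sD)\chi)(\theta)\,G(f)\,\dd\mu^\#,\qquad
M_\chi\big(Ph(P^2)G\big)=0,
\]
for rational $h$ and $G\in\C[a,\bar a]$. Thus $\Delta$ acts on $\chi$ as
$1-\frac12\partial_\theta$.

For $H\in\C(P)[a]$, let $H^\dagger$ be obtained by the substitutions
$a_n\to\bar a_n$ and $P\to-P$, leaving complex constants unchanged. For formal
variables $j=(j_n)_{n\ge1}$, set
\[
\phi_n=Q\delta_n-2iP\gamma_n,\qquad
E(j)=\exp\Big(\sum_nj_n\phi_n-\sum_{m,n}j_mj_ng_{mn}\Big).
\]

\begin{theorem}[Moment formula]\label{T:moments}
Let $c\in\C$. There is a unique $\C(P)$-linear map
$\ell:\C(P)[a,\bar a]\to\C(P)$ such that, as formal series in $j$ and $j'$,
\begin{equation}\label{E:gauss}
\ell\big(E(j)E(j')^\dagger\big)=\exp\Big(2\sum_{n\ge1}\frac{j_nj'_n}n\Big).
\end{equation}
Every $T$-admissible measure with central charge $c$ satisfies
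$M_\chi(G)=M_\chi(\ell(G))$ for all $G\in\C(P)[a,\bar a]$ and $\chi\in\cT$.
\end{theorem}

This is an algebraic relative of the coupling of SLE with the Gaussian free field
\cite{She16}, which we do not use.

\subsection{Organisation and notations}
Section \ref{S:ibp} derives the integration by parts formulas, and Section
\ref{S:fock} proves Theorem \ref{T:moments}. The two parts of Theorem \ref{T:main}
are proved in Sections \ref{S:unique} and \ref{S:nonexist}, and Theorem
\ref{T:continua} in Section \ref{S:continua}. Constants $C$ and $O(1)$ may depend
on $c$, $T$ and $\mu$, but not on $\eta$.

\section{Integration by parts}\label{S:ibp}

\subsection{Preliminaries}
The theorems of Koebe and Grunsky \cite{Pom75} give, for $f\in\cU$ and
$|z|,|w|\le x<1$,
\begin{equation}\label{E:koebe}
|\gamma(z)|+|\delta(z)|+|g(z,w)|\le C\log\frac2{1-x},\qquad
|\delta'(z)|+\Big|\frac{f''(z)}{f'(z)}\Big|\le\frac C{1-x}.
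\end{equation}
Moreover, every $\eta\in\cK$ lies in $\{e^r/4\le|w|\le4e^R\}$. Therefore, on
$\{\theta\le T\}$,
\begin{equation}\label{E:bounded}
\frac14\le\Big|\frac{f(z)}z\Big|\le4e^T,\qquad \int_\D|f'|^2\le C,\qquad
\sum_nn|\gamma_n|^2=\frac1\pi\int_\D|\gamma'|^2\le C .
\end{equation}
The last bound follows from $|\gamma'|\le C(1+|f'|)$.

Let $\mu$ be a weak restriction measure. Then $|\mu|$ is one too, with central
charge $\Re c$. By M\"obius invariance of $\Lambda^*$, both are invariant under
dilations and rotations. The map $\eta\mapsto(R,f)$ is a Borel isomorphism from
$\cJ_{0,\infty}$ onto $\R\times\cE$ for a Borel set $\cE\subset\cU$, by the
Lusin--Souslin theorem (see \cite[Appendix B]{BJ24}). On $\cJ_{0,\infty}$, the
thickness is a function of $f$. If $\mu$ is $T$-admissible and carried by
$\cJ_{0,\infty}$, dilation invariance gives
\begin{equation}\label{E:product}
\mu=\dd R\otimes f_*\mu^\#\qquad\text{on }\{\theta<T\}.
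\end{equation}

\begin{lemma}\label{L:local}
Let $\mu$ be a locally finite weak restriction measure on $\cJ_{0,\infty}$. Then
$\mu$ is $T$-admissible for some $T>0$. If $\mu\neq0$, then
$|\mu^\#|(\theta<s)>0$ for all $s>0$.
\end{lemma}

\begin{proof}
Suppose that $R(\eta_n)\to0$ and $\theta(\eta_n)\to0$. Take subsequential limits of
the interior and exterior uniformising maps. They have disjoint images, and
derivative $1$ at $0$ and at $\infty$ respectively. By the area theorem they are
$z$ and $z+b$, and disjointness gives $b=0$. Thus $\eta_n$ tends to the unit
circle. It follows that $\{0\le R<T,\ \theta<T\}$ has finite mass for small $T$.
Finitely many dilates of this set cover $\{0\le R<1,\ \theta<T\}$.

Now suppose that $|\mu^\#|(\theta<s)=0$, so that $|\mu|(\theta<s)=0$. Let $D$ be the
exterior of a simple polygon with rational vertices surrounding $0$. Let $\Phi_D$
map $D$ conformally onto $\hat\C\setminus\bar\D$, fixing $\infty$. For
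$\eta\subset D$ we have $r(\Phi_D\eta)\ge0$ and
$R(\Phi_D\eta)=R(\eta)-R(\partial D)$. By restriction, the set
$\{\eta\subset D:R(\eta)-R(\partial D)<s\}$ is null. These countably many sets
cover $\cJ_{0,\infty}$. Indeed, if polygons exhaust the interior of a Jordan curve,
their capacities converge to that of the curve by the kernel theorem.
\end{proof}

\subsection{Variational formulas}
Define derivations $\bK_n$ ($n\ge1$), $\bN$, $\xi_1$, $\xi_2$ of $\C[a]$ by their
action on the Taylor coefficients of $f$:
\begin{gather*}
\bK_nf=z^{n+1}f',\qquad \bN f=zf'-f,\\
\xi_1f=f'-1-2a_1f,\qquad \xi_2f=\frac{f'}z-\frac1f-3a_1+(a_1^2-4a_2)f .
\end{gather*}
Each right-hand side is $O(z^2)$, and $\bN$ multiplies a monomial by its degree.
Put $s_1=0$ and $s_2=a_2-a_1^2$.

Fix $k\in\{1,2\}$ and $\zeta\in\C$. The flow of $v(w)=\zeta w^{1-k}$ is
$\Phi_t(w)=w(1+kt\zeta w^{-k})^{1/k}$. Fix $D=\hat\C\setminus d\bar\D$ with $d>0$.
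For small real $t$, the map $\Phi_t$ is conformal on $D$, omits $\frac d2\D$ and
preserves $R$. For $\eta\in\cK$ contained in $D$, set
\[
A_t(\eta)=\Lambda^*(\Phi_t\eta,\partial\Phi_t(D))-\Lambda^*(\eta,\partial D).
\]
In the rest of this section we allow any uniformising map $F=\rho f$ of
$\inte(\eta)$, with $\rho\in\C\setminus\{0\}$ and $f\in\cU$. Another choice
multiplies $\rho$ by $e^{i\varphi}$ and $a_n$ by $e^{in\varphi}$, for some real
$\varphi$.

\begin{lemma}\label{L:var}
Let $\eta\in\cK$ be contained in $D$, and put $\tau=\zeta\rho^{-k}$. One can choose
uniformising maps of $\inte(\Phi_t\eta)$ such that, at $t=0$,
\begin{equation}\label{E:var}
\dot\rho=\tau\beta_k\rho,\qquad \dot f=\tau\,U_kf+\bar\tau\,V_kf,
\end{equation}
where
\begin{align*}
\beta_1&=-2a_1,& U_1&=-\xi_1,& V_1&=\bK_1,\\
\beta_2&=7a_1^2-4a_2,& U_2&=-\xi_2+3a_1\xi_1,& V_2&=\bK_2-3\bar a_1\bK_1 .
\end{align*}
Moreover,
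\begin{equation}\label{E:anomaly}
A_t(\eta)=-2\int_0^t\Re\big(\zeta\rho^{-k}s_k\big)(\Phi_u\eta)\,\dd u .
\end{equation}
\end{lemma}

\begin{proof}
The map $\Phi_t\circ F$ is univalent in an annulus $\{x<|z|<1\}$ and analytic in
$t$. Goluzin's variational formula \cite[Chapter III, \S3]{Gol69}, which requires no
boundary regularity, gives uniformising maps with
\[
\dot F(z)=v(F(z))-zF'(z)S(z)+zF'(z)\overline{S(1/\bar z)} .
\]
Here $S$ is the sum of the negative powers in the Laurent series of $v(F)/(zF')$.
We find $S=\tau z^{-1}$ if $k=1$, and $S=\tau(z^{-2}-3a_1z^{-1})$ if $k=2$. Hence
$\dot F/\rho$ equals respectively
\[
\tau(1-f')+\bar\tau z^2f'\qquad\text{and}\qquad
\tau\Big(\frac1f-\frac{f'}z+3a_1f'\Big)+\bar\tau(z^3-3\bar a_1z^2)f' .
\]
The coefficient of $z$ is $\tau\beta_k$, and subtracting $\tau\beta_kf$ gives
\eqref{E:var}.

For an analytic Jordan curve, it is known that
\begin{equation}\label{E:energy}
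A_t(\eta)=-\frac1{12}\big(I^L(\Phi_t\eta)-I^L(\eta)\big),\qquad
\frac{\dd}{\dd t}\Big|_{t=0}A_t(\eta)
=\frac13\Re\operatorname{Res}_0\big(v\,\mathcal S(F^{-1})\big),
\end{equation}
where $I^L$ is the Loewner energy and $\mathcal S$ the Schwarzian derivative. The
first identity holds for any conformal map of a simply connected neighbourhood of
$\eta$, by \cite[Theorem 4.1]{Wan21} and \cite[Theorem 2.5]{CW24}. The second is
the formula for the differential of $I^L$ \cite{TT06,SW24}; see
\cite[Proposition 3.1]{GQW25}. Since $\mathcal S(F^{-1})(0)=-6\rho^{-2}s_2$,
integrating along the flow gives \eqref{E:anomaly} for analytic curves.

For general $\eta$, apply this to $\eta_x=F(x\partial\D)$ and let $x\uparrow1$. For
each $u$, the domains $\inte(\Phi_u\eta_x)$ increase to $\inte(\Phi_u\eta)$. So the
integrand in \eqref{E:anomaly} converges boundedly. The difference
$\Lambda^*(\Phi_u\eta_x,\partial\Phi_u(D))-\Lambda^*(\Phi_u\eta,\partial\Phi_u(D))$
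is the mass of the Brownian loops in $\inte(\Phi_u\eta)$ which hit both
$\Phi_u\eta_x$ and $\partial\Phi_u(D)$. It is finite and decreases to $0$. Hence
$A_t(\eta_x)\to A_t(\eta)$.
\end{proof}

\begin{remark}\label{R:counting}
By the first identity in \eqref{E:energy}, the measure which gives mass
$e^{cI^L(\eta)/24}$ to each analytic curve satisfies the restriction identity, for
any $c$. It is of course not $\sigma$-finite.
\end{remark}

\subsection{The localised identities}
On $\C(P)[a]$, set $\bK_0=\Delta+\bN$ and
\[
\bK_{-1}=\xi_1+2\Delta a_1,\qquad
\bK_{-2}=\xi_2+\Delta(4a_2-a_1^2)+\frac{26-c}2s_2 .
\]
These are the operators of Kirillov and Yuriev \cite{KY88}, with central charge
$26-c$. For the SLE loop measure, integration by parts along $\Phi_t$ is due to
\cite{BJ24,GQW25}, and the passage from $c$ to $26-c$ is due to \cite{BJ25}. We need
a local version, for only two generators.

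\begin{proposition}\label{P:ward}
Let $\mu$ be $T$-admissible, $\chi\in\cT$ and $k\in\{1,2\}$. For all monomials $G,H$
in $a$,
\[
M_\chi(\bK_{-k}G\cdot\bar H)=M_\chi(G\cdot\overline{\bK_kH}).
\]
\end{proposition}

\begin{proof}
By rotation invariance, both sides vanish unless $\deg H=\deg G+k$, which we
assume. Then
\[
\Psi(\eta)=\mathbf 1_{0\le R<1}\,\chi(\theta)\rho^kG\bar H
\]
does not depend on the choice of uniformising map. Take $d=e^{-T}/8$. For small
$t$, every $\eta$ with $\Psi(\eta)\ne0$ lies in $\Phi_t(D)$, and restriction gives
\[
\int\Psi\,\dd\mu=\int_{\eta\subset D}\Psi(\Phi_t\eta)\,e^{-\frac c2A_t(\eta)}\,
\dd\mu(\eta).
\]
On $\{\eta\subset D,\ 0\le R<1\}$, the quantities $|\rho|^{\pm1}$ and each $a_n$ stay
bounded along the flow for small $t$. By Lemma \ref{L:var}, applied at each time,
$\theta(\Phi_t\eta)$ and the integrand are Lipschitz in $t$, uniformly in $\eta$. In
particular, for small $t$ the integrand vanishes outside
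$\{0\le R<1,\ \theta<T\}$, which has finite mass. We may therefore differentiate
under the integral at $t=0$.

The result has the form $\zeta I+\bar\zeta I'=0$ for all $\zeta\in\C$, so $I=0$.
Since $\dot\theta=-\Re(\tau\beta_k)$ and $k\chi-\frac12\chi'=(\Delta+k-1)\chi$, this
reads
\[
M_\chi\Big(\big((\Delta+k-1)\beta_k+U_k+\tfrac c2s_k\big)G\cdot\bar H
+G\cdot\overline{V_kH}\Big)=0 .
\]
For $k=1$ this is the claim. For $k=2$, we have
$\overline{V_2H}=\overline{\bK_2H}-3a_1\overline{\bK_1H}$. Applying the case $k=1$
to $a_1G$ shows that $M_\chi(G\cdot\overline{\bK_2H})=M_\chi(G'\bar H)$, where
\[
G'=3\bK_{-1}(a_1G)-\big((\Delta+1)\beta_2+U_2+\tfrac c2s_2\big)G .
\]
Finally $\xi_1a_1=3a_2-2a_1^2$, so
\[
G'=\big(\xi_2+9a_2-6a_1^2+6\Delta a_1^2-(\Delta+1)(7a_1^2-4a_2)-\tfrac c2s_2\big)G
=\bK_{-2}G .\qedhere
\]
\end{proof}

\section{Fock representation}\label{S:fock}

In this section we prove Theorem \ref{T:moments}. Let $\cF=\C(P)[x_1,x_2,\dots]$,
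with $\deg x_n=n$ and $\partial_n=\partial/\partial x_n$. Set $\bL_0=\Delta+\deg$
and, for $k\ge1$,
\begin{align*}
\bL_k&=\sum_nnx_n\partial_{n+k}+(Qk-2iP)\partial_k-\sum_{m+n=k}\partial_m\partial_n,\\
\bL_{-k}&=\sum_n(n+k)x_{n+k}\partial_n+\frac k2(Qk+2iP)x_k
-\frac14\sum_{m+n=k}mn\,x_mx_n,
\end{align*}
where $m,n\ge1$. This is the Feigin--Fuchs oscillator representation (see
\cite[Section 3.4]{KR87}), with central charge $1+6Q^2=26-c$:
\begin{equation}\label{E:vir}
[\bL_l,\bL_{-k}]=(l+k)\bL_{l-k}+\frac{26-c}{12}(l^3-l)\mathbf 1_{l=k},
\qquad k,l\in\mathbb Z .
\end{equation}
Let $\langle x,y\rangle$ be the form on $\cF$ which is linear in $x$, semilinear in
$y$ for $P\mapsto-P$, and satisfies
$\langle e^{\sum j_nx_n},e^{\sum j'_nx_n}\rangle=\exp(2\sum j_nj_n'/n)$. The adjoint
of $x_n$ is $\frac2n\partial_n$, so that
$\langle\bL_{-k}x,y\rangle=\langle x,\bL_ky\rangle$.

Define a degree-preserving $\C(P)$-linear map $\cV:\cF\to\C(P)[a]$ by
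\[
\cV\big(e^{\sum j_nx_n}\big)=E(j).
\]
Representing a univalent function by the Gaussian of its Grunsky matrix is a
classical idea (compare \cite{KY88}). We check what we need directly.

\begin{lemma}\label{L:fock}
The space $\cF$ is generated from $1$ by $\bL_{-1}$ and $\bL_{-2}$. The map $\cV$ is
bijective, and $\cV\bL_k=\bK_k\cV$ for $|k|\le2$.
\end{lemma}

\begin{proof}
For $k_1,\dots,k_q\ge1$, we have, up to lower powers of $P$,
\[
\bL_{-k_1}\cdots\bL_{-k_q}1=(iP)^q\prod_ik_ix_{k_i}+\cdots,\qquad
\cV\Big(\prod_ix_{k_i}\Big)=(-2iP)^q\prod_i\gamma_{k_i}+\cdots .
\]
The monomials in the $\gamma_n$ form a basis of $\C[a]$, since $\gamma_n-a_n$ depends
only on $a_1,\dots,a_{n-1}$. Let $(k_i)$ run over the partitions of a given integer.
The determinant of each family then has a non-zero leading coefficient in $P$, so
both families are bases. By \eqref{E:vir}, $\bL_{-1}$ and $\bL_{-2}$ generate all the
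$\bL_{-k}$. This proves the first two claims.

The relation for $k=0$ is clear. For $k\ge1$, the definition of $\bK_k$ gives
\begin{gather*}
\bK_k\gamma=z^{k+1}\gamma'+z^k,\qquad \bK_k\delta=z^{k+1}\delta'+kz^k,\\
\bK_kg=(z^{k+1}\partial_z+w^{k+1}\partial_w)g+\sum_{m+n=k}z^mw^n .
\end{gather*}
Hence $\bK_k$ acts on $E(j)$ as
$\sum_nnj_{n+k}\partial_{j_n}+(Qk-2iP)j_k-\sum_{m+n=k}j_mj_n$. This is also how
$\bL_k$ acts on $e^{\sum j_nx_n}$, so $\cV\bL_k=\bK_k\cV$.

For negative indices, first apply the following commutators to $f$ to check that
\[
[\bK_1,\xi_1]=2\bN,\quad[\bK_2,\xi_1]=3\bK_1,\quad[\bK_1,\xi_2]=3\xi_1,\quad
[\bK_2,\xi_2]=4\bN .
\]
Also $\bK_1a_1=\bK_2a_2=1$, $\bK_1a_2=2a_1$ and $\bK_2a_1=0$. It follows that the
operators $\bK$ satisfy \eqref{E:vir} for $k,l\in\{1,2\}$. Put
$Y_k=\cV\bL_{-k}-\bK_{-k}\cV$ for $-1\le k\le2$, so that $Y_{-1}=Y_0=0$. For
$k,l\in\{1,2\}$ we obtain
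\[
\bK_lY_k=Y_k\bL_l+(l+k)Y_{k-l}.
\]
We show that $Y_kx=0$ for homogeneous $x$ by induction on $\deg x$, first for $k=1$
and then for $k=2$. By the display and the induction hypothesis, $G=Y_kx$ is killed
by $\bK_1$ and $\bK_2$. It is then killed by every $\bK_n$, $n\ge1$, because
$[\bK_1,\bK_n]=(1-n)\bK_{n+1}$. If $a_n$ were the last variable occurring in $G$, we
would have $\bK_nG=\partial G/\partial a_n\ne0$. So $G$ is constant. Being
homogeneous of positive degree, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:moments}]
Equation \eqref{E:gauss} says that $\ell(\cV x\cdot(\cV y)^\dagger)=\langle x,y\rangle$.
Since $\cV$ is bijective, this defines $\ell$ uniquely.

Write $G\equiv G'$ if $M_\chi(h(G-G'))=0$ for all $h\in\C(P)$ and $\chi\in\cT$. When
$G-G'$ is even in $P$, it suffices to check this for $h=1$, since rational functions
of $\sD$ preserve $\cT$. Thus Proposition \ref{P:ward} gives
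$\bK_{-k}G\cdot H^\dagger\equiv G\cdot(\bK_kH)^\dagger$ for $k=1,2$, first for
monomials and then for all $G,H\in\C(P)[a]$.

We claim that $\cV x\cdot(\cV y)^\dagger\equiv\langle x,y\rangle$ for all $x,y\in\cF$.
For $x=1$, this follows from rotation invariance. If it holds for some $x$ and all
$y$, then for $k=1,2$,
\[
\cV\bL_{-k}x\cdot(\cV y)^\dagger=\bK_{-k}\cV x\cdot(\cV y)^\dagger
\equiv\cV x\cdot(\cV\bL_ky)^\dagger\equiv\langle x,\bL_ky\rangle
=\langle\bL_{-k}x,y\rangle .
\]
The claim follows from Lemma \ref{L:fock}. Hence $G\equiv\ell(G)$ for all $G$.
\end{proof}

\section{Uniqueness of restriction measures}\label{S:unique}

Let $c\le1$ and $\nu=\nu_c$. Write $m_\mu(s)=\mu^\#(\theta<s)$, which vanishes for
$s\le0$. By Lemma \ref{L:local}, $m_\nu(s)>0$ for $s>0$.

\begin{lemma}\label{L:fubini}
Let $\mu$ be $T$-admissible with central charge $c$. For $t\le T$ and every bounded
Borel function $G$ on $\cU$,
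\[
\int G(f)\,m_\nu(t-\theta)\,\dd\mu^\#=\int G(f)\,m_\mu(t-\theta)\,\dd\nu^\# .
\]
\end{lemma}

\begin{proof}
By the Stone--Weierstrass theorem, we may take $G\in\C[a,\bar a]$. Let $h(P^2)$ be
the even part of $\ell(G)$. Write $(\theta,f)$ for the variables under $\mu^\#$ and
$(\tilde\theta,\tilde f)$ for those under $\nu^\#$. Apply Theorem \ref{T:moments} to
each measure in turn, with a shift of $\chi\in\cT$ as test function. This gives
\[
\iint\chi(\theta+\tilde\theta)G(f)\,\dd\mu^\#\dd\nu^\#
=\iint(h(\sD)\chi)(\theta+\tilde\theta)\,\dd\mu^\#\dd\nu^\#
=\iint\chi(\theta+\tilde\theta)G(\tilde f)\,\dd\mu^\#\dd\nu^\# .
\]
Now let $\chi$ increase to $\mathbf 1_{[0,t)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(1)]
A restriction measure on $\cJ$ is M\"obius invariant, and countably many M\"obius
images of $\cJ_{0,\infty}$ cover $\cJ$. So in both parts of the theorem, it suffices
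to treat weak restriction measures on $\cJ_{0,\infty}$.

Take $T$ from Lemma \ref{L:local}. The function $q=m_\mu/m_\nu$ is left-continuous on
$(0,T)$. Since $\theta$ is a function of $f$, Lemma \ref{L:fubini} says that
\[
f_*\mu^\#=q(t-\theta)\,f_*\nu^\#\qquad\text{on }\{\theta<t\},\quad
\text{for each }t<T .
\]
Hence, for $\nu^\#$-a.e.\ $\eta$, the value $q(t-\theta(\eta))$ is the same for all
rational $t\in(\theta(\eta),T)$. By left-continuity, $q$ is constant on
$(0,T-\theta(\eta))$. As $\theta$ takes arbitrarily small values with positive
$\nu^\#$-measure, $q$ is constant on $(0,T)$. By \eqref{E:product}, the weak
restriction measure $\mu-q\nu$ vanishes on $\{\theta<T\}$. By Lemma \ref{L:local},
it is zero.
\end{proof}

\section{Non-existence}\label{S:nonexist}

Most of this section is devoted to the following statement.

\begin{proposition}\label{P:positive}
Let $\mu$ be a positive $T$-admissible measure on $\cK$ with central charge $c\in\R$
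and $\mu^\#(\theta<T)>0$. Then $c\le1$.
\end{proposition}

\subsection{The case \texorpdfstring{$c\ge25$}{c at least 25}}
Let $\mu$ be any $T$-admissible measure, with $c\in\C$. By \eqref{E:gauss},
$\ell(\phi_n\phi_n^\dagger)=2/n$. The even part of $\phi_n\phi_n^\dagger$ is
$Q^2|\delta_n|^2+4P^2|\gamma_n|^2$, so Theorem \ref{T:moments} gives
\[
Q^2\int\chi(\theta)|\delta_n|^2\,\dd\mu^\#+4\int(\sD\chi)(\theta)|\gamma_n|^2\,\dd\mu^\#
=\frac2n\int\chi(\theta)\,\dd\mu^\# .
\]
Multiply by $n$, average over $n\le N$ and use \eqref{E:bounded}. We obtain
\begin{equation}\label{E:variance}
\lim_{N\to\infty}Q^2\int\chi(\theta)\Sigma_N\,\dd\mu^\#=2\int\chi(\theta)\,\dd\mu^\#,
\qquad\text{where }\Sigma_N=\frac1N\sum_{n=1}^Nn|\delta_n|^2 .
\end{equation}
Under the assumptions of Proposition \ref{P:positive}, choose $\chi\ge0$ with positive
integral. Then \eqref{E:variance} forces $Q^2>0$, that is, $c<25$.

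\subsection{The case \texorpdfstring{$1<c<25$}{c between 1 and 25}}
Let $\mu$ be as in Proposition \ref{P:positive}, and suppose that $1<c<25$. We take
$Q\in(0,2)$. The first step is to turn \eqref{E:gauss} into a statement about positive
random variables, in which a large number $p$ replaces $P$.

Fix $t_1<t_2<T$ with $\mu^\#(\theta\le t_1)>0$. For a large integer $L$, set
\[
p=L^3,\qquad\lambda=p^2-\frac{c-1}{24}.
\]
Under $\E_L$, let $\eta$ have law proportional to
$\mathbf 1_{\theta\le t_2}e^{-2\lambda\theta}\mu^\#$, and let $\sigma$ be an
independent uniform sign. Constants below do not depend on $L$. For $z,w\in[0,1)$, put
$\Gamma(z,w)=\Re g(z,w)-\log(1-zw)$. Given \emph{charges} $\alpha_1,\alpha_2\in[-1,1]$
at points $w_1,w_2\in[0,1-e^{-L}]$, define
\begin{equation}\label{E:Z}
Z=\exp\Big(2\sum_i\alpha_i\big(Q\Re\delta(w_i)+2\sigma p\Im\gamma(w_i)\big)
-2\sum_{i,k}\alpha_i\alpha_k\Gamma(w_i,w_k)\Big).
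\end{equation}

\begin{lemma}\label{L:Z}
As $L\to\infty$, we have $\E_L[Z]\to1$, uniformly in the charges and the points.
\end{lemma}

\begin{proof}
Choose a Gevrey cutoff $\chi_0\in\cT$, equal to $1$ on $[0,t_2]$, with
$|\chi_0^{(k)}|\le C^{k+1}k^{3k/2}$ for all $k$ (see \cite[Sections 1.3--1.4]{Hor90}).
Let $\chi=\chi_0e^{-2\lambda\theta}$. Then
$\sD^k\chi=e^{-2\lambda\theta}(p^2-\frac12\partial_\theta)^k\chi_0$, so that
\[
|\sD^k\chi|\le Ce^{-2\lambda\theta}(p^2+Ck^{3/2})^k
\le Ce^{-2\lambda\theta}2^k(p^{2k}+C^kk^{3k/2}).
\]
We have $k^{3k/2}/(2k)!\le C^k/\sqrt{k!}$, and $\sum_ky^k/\sqrt{k!}\le\sqrt2e^{y^2}$ by
Cauchy--Schwarz. Hence, for all $y\ge0$,
\begin{equation}\label{E:gevrey}
\sum_{k\ge0}\frac{y^{2k}}{(2k)!}|\sD^k\chi(\theta)|
\le Ce^{-2\lambda\theta}e^{Cpy+Cy^4}.
\end{equation}

In \eqref{E:gauss}, substitute $j_n=j_n'=u^n(\alpha_1w_1^n+\alpha_2w_2^n)$, with $u$ a
formal variable. The right-hand side becomes
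$N(u)=\prod_{i,k}(1-u^2w_iw_k)^{-2\alpha_i\alpha_k}$. The product $E(j)E(j')^\dagger$
becomes $e^{B(u)+PW(u)}$, where
\[
B=2Q\sum_nj_n\Re\delta_n-2\sum_{m,n}j_mj_n\Re g_{mn},\qquad W=4\sum_nj_n\Im\gamma_n .
\]
Theorem \ref{T:moments} gives the identity of formal series in $u$
\begin{equation}\label{E:summed}
\int e^{B(u)}\sum_{k\ge0}\frac{W(u)^{2k}}{(2k)!}\,(\sD^k\chi)(\theta)\,\dd\mu^\#
=N(u)\int\chi(\theta)\,\dd\mu^\# .
\end{equation}
On a neighbourhood of $\{|u|\le1\}$, the functions $B$ and $W$ are holomorphic and
bounded uniformly in $f\in\cU$. They vanish at $u=0$. By \eqref{E:gevrey}, both sides of
\eqref{E:summed} are holomorphic there, and their Taylor series are the formal ones. So
\eqref{E:summed} holds at $u=1$.

Note that $Z=e^{B(1)+\sigma pW(1)}/N(1)$, and that $|B(1)|+|W(1)|+|\log N(1)|\le CL$ by
\eqref{E:koebe}. On $\{\theta\le t_2\}$, the sum in \eqref{E:summed} equals
$e^{-2\lambda\theta}\cosh(pW(1))$. On $\{t_2<\theta<T\}$ we bound it by \eqref{E:gevrey}.
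Divide \eqref{E:summed} by $N(1)$ and by the normalising constant of $\E_L$, which is at
least $\mu^\#(\theta\le t_1)e^{-2\lambda t_1}$. We obtain
\[
|\E_L[Z]-1|\le C\exp\big(CL^4-2\lambda(t_2-t_1)\big),
\]
which tends to $0$ because $\lambda\sim L^6$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:positive}]
It remains to exclude $1<c<25$. For $s\in[0,L]$, set
\[
z_s=1-e^{-s},\qquad X_s=\log|f'(z_s)|-s,\qquad\omega_s=2\sigma p\Im\gamma(z_s).
\]
Thus $e^{X_s}$ is comparable to the distance from $f(z_s)$ to the boundary of $f(\D)$,
and $\omega_s$ measures winding around the origin. We weight $\E_L$ by a charge $Q/4$ at
$z_L$, and use a second, small charge to control $X$ and $\omega$.

\textbf{Step 1. Deterministic bounds.} By \eqref{E:bounded},
\begin{equation}\label{E:det}
\Re\delta(z_s)=X_s+s+O(1),\qquad\Gamma(z_s,z_s)=X_s+2s+O(1),\qquad
\Gamma(z_s,z_{s'})\le2s+C .
\end{equation}
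The last bound uses the Schwarz--Pick inequality $|f(z)-f(w)|\le C|z-w|/(1-zw)$ and
$1-z_sz_{s'}\ge e^{-s}$. In particular $X_s\le C$. Moreover,
\begin{equation}\label{E:lip}
\Big|\frac{\dd X_s}{\dd s}\Big|\le C,\qquad
\Big|\frac{\dd\omega_s}{\dd s}\Big|\le Cp\,e^{X_s}.
\end{equation}
The first bound follows from \eqref{E:koebe}. For the second, note that
$|\Im\gamma'|=|\Im(f'/f)|\le8|f'|$ on $[\frac12,1)$, while $|\gamma'|$ and $1/|f'|$ are
bounded on $[0,\frac12]$.

\textbf{Step 2. A likely event.} Fix $\eps\in(0,1)$. Let $Z^0$ be the variable
\eqref{E:Z} with the single charge $Q/4$ at $z_L$. Define $Z^+_s$ by adding a charge
$\eps$ at $z_s$, and $Z^-$ by adding instead a charge $-\eps$ at $z_L$. From
\eqref{E:det},
\begin{align}
\log Z^0&=\tfrac{Q^2}4L+\tfrac{3Q^2}8X_L+\tfrac Q2\omega_L+O(1),\label{E:Z0}\\
\log(Z^+_s/Z^0)&\ge2\eps(QX_s+\omega_s)-4\eps^2L-C,\notag\\
\log(Z^-/Z^0)&\ge-2\eps(\tfrac Q2X_L+\omega_L)-4\eps^2L-C .\notag
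\end{align}
The grid $I=[0,L]\cap p^{-1}\mathbb Z$ has $L^4+1$ points. Let $\cG$ be the event that
\[
QX_s+\omega_s\le3\eps L\ \text{ for all }s\in I,\qquad\text{and}\qquad
\tfrac Q2X_L+\omega_L\ge-3\eps L .
\]
Outside $\cG$, we have $Z^0\le Ce^{-2\eps^2L}(Z^-+\sum_{s\in I}Z_s^+)$. By Lemma
\ref{L:Z}, it follows that
\begin{equation}\label{E:likely}
\E_L[Z^0\mathbf 1_\cG]\to1\qquad\text{as }L\to\infty .
\end{equation}

\textbf{Step 3. The winding is small.} We work on $\cG$. By \eqref{E:lip},
$QX_s+\omega_s\le3\eps L+C$ for all $s\in[0,L]$. Let $s_*$ be the last $s\in[0,L]$ with
$X_s\ge-\eps L$; it exists because $X_0=0$. By \eqref{E:lip} again,
$|\omega_L-\omega_{s_*}|\le CpLe^{-\eps L}\le1$ for large $L$. Since $Q<2$, we deduce
\[
\omega_L\le5\eps L+C,\qquad\text{and then}\qquad X_L\ge-\frac{16\eps}QL-C .
\]
Combining these bounds with \eqref{E:Z0} and $X_L\le C$ gives
\begin{equation}\label{E:pointwise}
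Z^0\mathbf 1_\cG\le C\exp\Big(\Big(\frac{Q^2}4+5\eps+\frac{32\eps}Q\Big)L\Big)\,e^{2X_L}.
\end{equation}

\textbf{Step 4. Area.} Write $f=\sum f_nz^n$. By rotation invariance, the inequality
$nx^{2n-2}\le(1-x^2)^{-1}$ and \eqref{E:bounded},
\[
\E_L[e^{2X_L}]=e^{-2L}\,\E_L\Big[\sum_nn^2|f_n|^2z_L^{2n-2}\Big]
\le\frac{e^{-2L}}{1-z_L^2}\,\E_L\Big[\frac1\pi\int_\D|f'|^2\Big]\le Ce^{-L}.
\]
As $1-Q^2/4=(c-1)/24$, inequality \eqref{E:pointwise} yields
\[
\E_L[Z^0\mathbf 1_\cG]\le
C\exp\Big(\Big(-\frac{c-1}{24}+5\eps+\frac{32\eps}Q\Big)L\Big).
\]
For small $\eps$, this contradicts \eqref{E:likely}.
\end{proof}

\subsection{Complex measures}

\begin{proof}[Proof of Theorem \ref{T:main}(2)]
Let $\mu\ne0$ be a locally finite weak restriction measure on $\cJ_{0,\infty}$, and take
$T$ from Lemma \ref{L:local}. That lemma allows us to apply Proposition
\ref{P:positive} to $|\mu|$, so $\Re c\le1$. By part (1), $|\mu|$ is a multiple of
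$\nu=\nu_{\Re c}$. It remains to show that $c$ is real.

By \eqref{E:koebe} and Parseval's identity on the circle of radius $1-\frac1{2N}$, we
have $\sum_{n\le N}n^2|\delta_n|^2\le CN^2$. Summing over dyadic blocks gives
$0\le\Sigma_N\le C$. Along a subsequence, $\Sigma_N$ therefore converges weak-$*$ in
$L^\infty(\nu)$ to a real function $\Sigma$.

We claim that $\Sigma$ is constant. Let $\Phi:D_1\to D_2$ be as in the definition of
measures based at $0$, and let $\eta\subset D_1$. If $F$ uniformises $\inte(\eta)$, then
$\Phi\circ F$ uniformises $\inte(\Phi\eta)$. Up to a rotation of $z$, which does not
affect $|\delta_n|$, this replaces $\delta$ by $\delta+\psi\circ F$, where
$\psi(w)=\log(w\Phi'(w)/\Phi(w))$. The Dirichlet energy of $\psi\circ F$ is
$\int_{\inte(\eta)}|\psi'|^2<\infty$. By the triangle inequality in $\ell^2$,
\[
\Sigma_N(\Phi\eta)-\Sigma_N(\eta)\to0\qquad\text{for every }\eta\subset D_1 .
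\]
Since $\nu$ is also a weak restriction measure based at $0$, we get for all
$\Psi\in L^1(\nu_{D_2})$
\[
\int\Psi\,\Sigma_N\,\dd\nu_{D_2}=\int(\Psi\circ\Phi)(\Sigma_N\circ\Phi)\,\dd\nu_{D_1}
=\int(\Psi\circ\Phi)\,\Sigma_N\,\dd\nu_{D_1}+o(1).
\]
In the limit, $\Sigma\nu$ is a locally finite weak restriction measure based at $0$, with
central charge $\Re c$. The claim follows from part (1).

Now \eqref{E:variance} reads $(Q^2\Sigma-2)\int\chi(\theta)\,\dd\mu^\#=0$. Suppose that
$c$ is not real. Then $Q^2\Sigma\ne2$, so $M_\chi(1)=0$ for every $\chi\in\cT$. By
Theorem \ref{T:moments}, $M_\chi(G)=0$ for every polynomial $G$. Hence $f_*\mu^\#$
vanishes on $\{\theta<T\}$. By \eqref{E:product} and Lemma \ref{L:local}, $\mu=0$, a
contradiction.
\end{proof}

\section{Application to non-simple loops}\label{S:continua}

\begin{proof}[Proof of Theorem \ref{T:continua}]
After an inversion, $\mu$ is based at $\infty$ and the outer boundary becomes
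$b(\eta)=\partial\inte(\eta)$. The elements of $\cK$ contained in a given compact annulus
form a compact set, which has finite mass. So $\mu$ is $T$-admissible for all $T$.
Proposition \ref{P:positive}, with $T$ large, gives $c\le1$.

Let $\nu=\nu_c$. Lemma \ref{L:fubini} holds for all $t$ and shows that
$f_*\mu^\#\ll f_*\nu^\#$. In particular $f\in\cE$ almost everywhere, that is, $b(\eta)$
is a Jordan curve. By dilation invariance, the images of $\mu$ and $\nu$ under $(r,f)$
are $\dd r\otimes f_*\mu^\#$ and $\dd r\otimes f_*\nu^\#$. Hence $b_*\mu=h\nu$ for a Borel
function $h$ with values in $[0,\infty]$.

Let $\Phi:D_1\to D_2$ be as in the definition of measures based at $\infty$. The
complement of $D_i$ is connected and contains $0$, so $\eta\subset D_i$ if and only if
$b(\eta)\subset D_i$. In that case, a Brownian loop meeting $\partial D_i$ hits $\eta$ if
and only if it hits $b(\eta)$. Also $b(\Phi\eta)=\Phi(b(\eta))$. Thus $b_*\mu$ satisfies
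the same restriction identity as $\nu$, and $h\circ\Phi=h$ holds $\nu$-a.e.\ on
$\{\eta\subset D_1\}$. For each $n$, the measure $\min(h,n)\nu$ is then a locally finite
weak restriction measure. By Theorem \ref{T:main}, $\min(h,n)$ is constant. So $h$ is
constant, and it is non-zero because $\mu\ne0$.
\end{proof}

\begin{thebibliography}{GQW25}

\bibitem[BD16]{BD16} S. Benoist and J. Dub\'edat. An SLE$_2$ loop measure.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 52 (2016).

\bibitem[Ben16]{Ben16} S. Benoist. Classifying conformally invariant loop measures.
arXiv:1608.03950.

\bibitem[BJ24]{BJ24} G. Baverez and A. Jego. The CFT of SLE loop measures and the
Kontsevich--Suhov conjecture. arXiv:2407.09080.

\bibitem[BJ25]{BJ25} G. Baverez and A. Jego. Conformal welding and the
matter--Liouville--ghost factorisation. arXiv:2502.17076.

\bibitem[BS09]{BS09} D. Beliaev and S. Smirnov. Harmonic measure and SLE.
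\emph{Comm. Math. Phys.} 290 (2009).

\bibitem[Cai26]{Cai26} G. Cai. The Brownian loop-catcher. arXiv:2607.18070.

\bibitem[CG25]{CG25} G. Cai and Y. Gao. Uniqueness of generalized conformal restriction
measures and Malliavin--Kontsevich--Suhov measures for $c\in(0,1]$. arXiv:2502.05890.

\bibitem[CG26]{CG26} G. Cai and Y. Gao. Malliavin--Kontsevich--Suhov measures on the disk
and the crossing probability for Brownian loop soup. arXiv:2612.08603.

\bibitem[CP14]{CP14} A. Chavez and D. Pickrell. Werner's measure on self-avoiding loops
and welding. \emph{SIGMA} 10 (2014).

\bibitem[CW24]{CW24} M. Carfagnini and Y. Wang. Onsager--Machlup functional for
SLE$_\kappa$ loop measures. \emph{Comm. Math. Phys.} (2024). arXiv:2311.00209.

\bibitem[Dup00]{Dup00} B. Duplantier. Conformally invariant fractals and potential
theory. \emph{Phys. Rev. Lett.} 84 (2000).

\bibitem[FL13]{FL13} L. Field and G. Lawler. Reversed radial SLE and the Brownian loop
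measure. \emph{J. Stat. Phys.} 150 (2013).

\bibitem[Gol69]{Gol69} G. M. Goluzin. \emph{Geometric theory of functions of a complex
variable}. Amer. Math. Soc., 1969.

\bibitem[GQW25]{GQW25} M. Gordina, W. Qian and Y. Wang. Infinitesimal conformal
restriction and unitarizing measures for Virasoro algebra. \emph{J. Math. Pures Appl.}
(2025). arXiv:2407.09426.

\bibitem[H\"or90]{Hor90} L. H\"ormander. \emph{The analysis of linear partial
differential operators I}. Second edition, Springer, 1990.

\bibitem[KR87]{KR87} V. Kac and A. Raina. \emph{Bombay lectures on highest weight
representations of infinite dimensional Lie algebras}. World Scientific, 1987.

\bibitem[KS07]{KS07} M. Kontsevich and Y. Suhov. On Malliavin measures, SLE, and CFT.
\emph{Proc. Steklov Inst. Math.} 258 (2007).

\bibitem[KW16]{KW16} A. Kemppainen and W. Werner. The nested simple conformal loop
ensembles in the Riemann sphere. \emph{Probab. Theory Related Fields} 165 (2016).

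\bibitem[KY88]{KY88} A. Kirillov and D. Yuriev. Representations of the Virasoro algebra
by the orbit method. \emph{J. Geom. Phys.} 5 (1988).

\bibitem[LSW03]{LSW03} G. Lawler, O. Schramm and W. Werner. Conformal restriction: the
chordal case. \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem[Pom75]{Pom75} Ch. Pommerenke. \emph{Univalent functions}. Vandenhoeck \&
Ruprecht, 1975.

\bibitem[She16]{She16} S. Sheffield. Conformal weldings of random surfaces: SLE and the
quantum gravity zipper. \emph{Ann. Probab.} 44 (2016).

\bibitem[SW24]{SW24} J. Sung and Y. Wang. Quasiconformal deformation of the chordal
Loewner driving function and first variation of the Loewner energy. \emph{Math. Ann.}
(2024). arXiv:2305.08833.

\bibitem[TT06]{TT06} L. Takhtajan and L.-P. Teo. Weil--Petersson metric on the universal
Teichm\"uller space. \emph{Mem. Amer. Math. Soc.} 183 (2006).

\bibitem[Wan21]{Wan21} Y. Wang. A note on Loewner energy, conformal restriction and
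Werner's measure on self-avoiding loops. \emph{Ann. Inst. Fourier} (2021).
arXiv:1810.04578.

\bibitem[Wer08]{Wer08} W. Werner. The conformally invariant measure on self-avoiding
loops. \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem[Xie26]{Xie26} Z. Xie. Uniqueness of generalized conformal restriction measures.
arXiv:2611.13809.

\bibitem[Zha21]{Zha21} D. Zhan. SLE loop measures. \emph{Probab. Theory Related Fields}
179 (2021).

\end{thebibliography}
\end{document}
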